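# The classification of simply connected Sasaki–Einstein 5-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which closed simply connected 5-manifolds admit a Sasaki–Einstein metric. We also determine which closed simply connected spin 5-manifolds admit a positive Sasakian structure. The two lists differ by four infinite families.

## 1. Introduction

Grantcharov and Ornea [GO] introduced Sasakian reduction as a source of examples. Their first example is a Sasaki–Einstein metric on $S^2\times S^3$. A central question behind such constructions is which 5-manifolds carry these metrics. We answer it in the simply connected case.

A simply connected Sasaki–Einstein manifold is spin. By Smale [Sm], a closed simply connected spin 5-manifold is determined by its second homology. For $k\ge0$, $g\ge1$ and $m\ge2$, let $M(k,g,m)$ be the one with
$$H_2=\mathbb Z^k\oplus(\mathbb Z/m)^{2g}.$$
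It is often written $kM_\infty\#gM_m$. A Sasakian structure is *positive* if its basic first Chern class is positive. Sasaki–Einstein structures are positive.

| $m$ | $g$ | Sasaki–Einstein | positive Sasakian |
|---|---|---|---|
| $2$ | any | all $k$ | all $k$ |
| $3,4,5$ | $1$ | $k\le8$ | all $k$ |
| $\ge6$ | $1$ | $k\le8$, with $k\ne0$ if $30$ divides $m$ | the same |
| $3$ | $2$ | $k\le2$ | all $k$ |
| $3$ | $3$ | $k\le1$ | $k\le1$ |
| $3$ | $4$ | $k=0$ | $k=0$ |
| $4$ | $2$ | $k\le1$ | $k\le1$ |
| $5$ | $2$ | $k=0$ | $k=0$ |

**Theorem A.** *A closed simply connected 5-manifold admits a Sasaki–Einstein metric if and only if it is diffeomorphic to $S^5$, to a connected sum of copies of $S^2\times S^3$, or to a manifold $M(k,g,m)$ allowed by the third column.*

**Theorem B.** *A closed simply connected spin 5-manifold admits a positive Sasakian structure if and only if it is diffeomorphic to $S^5$, to a connected sum of copies of $S^2\times S^3$, or to a manifold $M(k,g,m)$ allowed by the fourth column.*

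No regularity of the Reeb flow is assumed. These theorems solve Problems (3) and (1) of Boyer and Nakamaye [BN].

### Previous results

We use the following results.

* **(P1)** Every connected sum of copies of $S^2\times S^3$ is Sasaki–Einstein. This was completed by Kollár [K3], after work of Tian–Yau and Boyer–Galicki–Nakamaye.
* **(P2)** Kollár proved that the nontrivial torsion of a simply connected positive Sasakian 5-manifold is $(\mathbb Z/m)^{2g}$ with $(m,g)$ as in the table, and that $k=0$ implies $30\nmid m$ [K1, 1.4, 1.6]. He also proved the last two rows of the table [K2, Theorem 7].
* **(P3)** All entries with $k=0$ are Sasaki–Einstein. This was completed by Park and Won [PW], after work of Boyer, Galicki, Kollár and Nakamaye.
* **(P4)** $M(1,2,3)$ and $M(1,3,3)$ are Sasaki–Einstein [BN, Theorem A].

Kollár also proved that $k\le8$ when $m\ge12$ [K1, 1.8]. Many entries with $g=1$ and $k\le8$ were known to be Sasaki–Einstein [BG, BN, K1]. For $m=2$ and $g\ge2$, existence was conjectured for $k\le8$. It was known for $k\le2$ [JKPW] and in a few further cases, such as $M(4,2,2)$ and $M(5,2,2)$ [BN].

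### What is new

1. $M(k,g,2)$ is Sasaki–Einstein for **all** $k$ and $g$. This proves the conjecture just mentioned and removes its bound on $k$.
2. The bound $k\le8$ holds for Sasaki–Einstein manifolds in the remaining range $3\le m\le11$.
3. For $m=3$ and $g\ge2$ the sharp bound is $k+g\le4$. The extremal example $M(2,2,3)$ is new.
4. Four infinite families have positive Sasakian structures whose contact bundle has $c_1=0$, yet have no Sasaki–Einstein metric at all. Kollár [K2] observed that all topological obstructions then known in dimension five already followed from those two conditions.

Curves of large orbifold multiplicity were used for constructions in [K3]. Our upper bounds borrow a vanishing argument from Shokurov's theory of complements. The extraction of a divisor of least log discrepancy comes from Keel and McKernan [KM].

## 2. Preliminaries

### 2.1. From 5-manifolds to surfaces

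A *del Pezzo orbifold* is a projective surface pair $(S,\Delta)$ that is locally a quotient of $\mathbb C^2$ by a cyclic group, with branch divisor $\Delta=\sum(1-1/m_\Gamma)\Gamma$, such that
$$A=-(K_S+\Delta)$$
is ample. Such a surface is rational. We put $m_\Gamma=1$ for curves not in $\Delta$.

For a prime divisor $v$ over $S$, let $a(v)$ be its log discrepancy for $(S,\Delta)$. Let $T(v)$ be the supremum of $v(D)$ over effective $\mathbb Q$-divisors $D\equiv A$. Curves and their strict transforms get the same name.

**(F1)** A positive Sasakian structure on a closed simply connected 5-manifold $L$ can be perturbed to a quasi-regular one [BG]. Then $L$ is a Seifert bundle over a del Pezzo orbifold. At most one component $C$ of $\Delta$ has positive genus $g$. If $m=m_C$, then
$$H_2(L,\mathbb Z)=\mathbb Z^{\rho(S)-1}\oplus(\mathbb Z/m)^{2g}$$
by [K1, 5.7, 6.3]. We write $b=1-1/m$.

**(F2)** If $L$ is Sasaki–Einstein and $H_2(L)$ has torsion, then the orbifold can be chosen so that
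$$T(v)\le3a(v)\quad\text{for all }v.\tag{K}$$

To see this, suppose first that the structure is irregular. A nearby quasi-regular structure has a quotient with a nontrivial $\mathbb C^*$-action preserving $\Delta$. This action fixes $C$ pointwise, so $S$ is birational to $C\times\mathbb P^1$, which is impossible. Thus the structure is quasi-regular, and its quotient is Kähler–Einstein, hence K-semistable [Be]. So $a(v)$ is at least the expected vanishing order of $A$ along $v$, which is at least $T(v)/3$ [BJ].

**(F3)** Conversely, suppose that $\pi_1^{\rm orb}(S,\Delta)=1$ and that the local groups act faithfully on the orbifold canonical bundle. We then call the orbifold *admissible*. The universal cover of its canonical circle bundle is a closed simply connected spin positive Sasakian manifold, Seifert fibred over $(S,\Delta)$. It is Sasaki–Einstein if the orbifold is Kähler–Einstein [BG, K1]. By [DK], the latter holds if
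$$(S,\Delta+D)\text{ is log canonical for every effective }D\equiv A.\tag{E}$$

At a toric point with rays $v_1,v_2$ and multiplicities $m_1,m_2$, the action is faithful exactly when $m_1v_1-m_2v_2$ is primitive. Indeed, the local group is $\mathbb Z^2/\langle m_1v_1,m_2v_2\rangle$. It acts through $e^{2\pi i\lambda}$, where $\lambda$ is linear and $\lambda(m_jv_j)=1$.

### 2.2. Local facts

We use the following standard facts [K4].

On a smooth surface, an effective boundary of multiplicity $\le1$ at a point has all exceptional log discrepancies $\ge1$ there. If the multiplicity is $<1$, they are all $>1$.

Let $G$ be a smooth curve on a klt surface $X$, and let $\delta_z$ be the coefficient of $z$ in the different $\mathrm{Diff}_G(0)$. For $\Theta\ge0$ not containing $G$, the pair $(X,G+\Theta)$ is log canonical (lc) at $z$ if and only if $\delta_z+(\Theta\cdot G)_z\le1$. It is plt if and only if the inequality is strict. We call this *inversion of adjunction*.

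If $\delta_z<1$, then locally $(X,G)\cong(\mathbb C^2,\{x=0\})/\mu_\iota$. In that case $\delta_z=1-1/\iota$, and local intersection numbers with $G$ lie in $\frac1\iota\mathbb Z$.

Suppose moreover that $(X,G+\Theta)$ is plt and that $\Theta$ has coefficients of the form $1-1/m'$. Then locally $\Theta=(1-1/m')\{y=0\}$ for some $m'\ge1$. The different of $\Theta$ is $1-1/r$, where $r=\iota m'$. We call $r$ the *order* of $z$.

### 2.3. A lattice lemma

Write lattice points as $(i,h)$. Consider the cone spanned by $(1,0)$ and a lattice point $Q=(-q,r)$, with $r\ge1$. Let $\varphi$ be a positive, convex, homogeneous, piecewise linear function on this cone, with $\varphi(1,0)=a$ and $\varphi(Q)=1$. Let $\lambda$ be the linear function with these two values. Put $p=1/a$ and $P_0=(p,0)$.

A *corner* is an interior lattice point $P$ with $\varphi(P)=1$ near which $\varphi$ is not linear. Its *weight* is
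$$\mu(P)=\frac{\lambda(P)-1}{a\,h(P)}=\frac{i-p}{h}+\frac{p+q}{r}.\tag{1}$$

Let $n(r)$ be the largest $n$ with $n(n+1)/2\le r-1$. Thus $n(r)$ equals $0,1,2,3,4$ for $r=1$, $2\le r\le3$, $4\le r\le6$, $7\le r\le10$, $11\le r\le15$ respectively.

**Lemma 1.** *Let $P_1,\dots,P_l$ be corners, ordered from $P_0$ to $Q$. Then $P_0,\dots,P_l,Q$ are in strictly convex position, and $\mu(P_1)>\dots>\mu(P_l)>0$. If all $h(P_j)\le r$, then*
$$l\le n(r)+r\mu(P_1).$$
*If in addition $r\le3$ and $r\mu(P_1)\le1$, then $l\le1$.*

*Proof.* The listed points are vertices of the convex polygon $\{\varphi\le1\}$. By (1), $\mu(P)$ measures the slope of the segment $P_0P$, and $\mu(Q)=0$. This gives the first assertions.

Put $P_{l+1}=Q$ and $e_j=P_{j+1}-P_j$ for $1\le j\le l$. These are distinct lattice vectors. Since $h$ is largest at $Q$, convexity gives $h(e_j)\ge0$. Also $\sum h(e_j)\le r-1$, so at most $n(r)$ distinct positive values of $h(e_j)$ occur.

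The linear function $\ell=\mu(P_1)h-\lambda/a$ vanishes on $P_1-P_0$ and equals $1$ on $(-1,0)$. By convexity $\ell(e_j)>0$, and $\sum\ell(e_j)=r\mu(P_1)$.

An edge with $h=0$ has $\ell\ge1$. Two edges with the same $h$ have values of $\ell$ differing by a nonzero integer. So all but at most $n(r)$ edges have $\ell\ge1$, and the others have $\ell>0$. Both remaining claims follow. ∎

## 3. Constructions

On the Hirzebruch surface $\mathbb F_n$, let $E$ be a section with $E^2=-n$ and let $F$ be a fibre. A curve of class $2E+(n+g+1)F$ has arithmetic genus $g$. We use three observations repeatedly.

**(a)** Suppose $S$ is a compactification of $\mathbb C^2$. A combination of all the curves at infinity, with positive coefficients and positive degree on each of them, is ample by Nakai's criterion.

**(b)** If $D\equiv A$, then $K_S+\Delta+D\equiv0$. So (E) can be checked after crepant transformation to any birational model.

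**(c)** Let $C=\{f=0\}\subset\mathbb C^2$ be smooth and irreducible, of degree two in $y$, with a vertical tangent. Then $\pi_1(\mathbb C^2\setminus C)=\mathbb Z$, generated by a meridian $\gamma$. Indeed, by Zariski–van Kampen the group is generated by the two meridians in a general vertical line, and the tangency identifies them. The meridian of a curve $\Gamma$ at infinity is $\gamma^{v_\Gamma(f)}$.

**Proposition 2.** *$M(k,g,2)$ is Sasaki–Einstein for all $k\ge1$ and $g\ge1$.*

*Proof for $k\ge2$.* Put $n=g-1$. On $\mathbb F_n$ take a general curve $C\in|2E+(2n+2)F|$ and a general fibre $F_0$. Then $C$ has genus $g$, and $K+\frac12C+E+F_0\equiv0$.

Starting with $E\cap F_0$, blow up nodes of the total transform of $E+F_0$, $k-2$ times in all. We obtain a surface $X$ and a chain $D_1=E,\dots,D_k=F_0$ with complement $\mathbb C^2$, such that
$$K_X+\tfrac12C+\sum D_i\equiv0.$$

A small perturbation of the pullback of $E+(n+1)F_0$ is an ample divisor $\sum t_iD_i$ with all $t_i>0$ and with degree greater than $t_1/2$ on $E$. These conditions are open and homogeneous in $t$. By the prime number theorem we may take $t_i=1/p_i$ for distinct primes $p_i\ge5$.

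Let $S\to X$ be the weighted blow-up of one point of $C\cap E$ whose exceptional curve $\Gamma$ has $v_\Gamma(E)=(p_1+1)/2$ and $v_\Gamma(C)=1$. Put
$$\Delta=\tfrac12C+\sum(1-1/p_i)D_i.$$
Then $A$ is the pullback of $\sum t_iD_i$ minus $\frac{t_1}2\Gamma$. Thus $A\equiv\sum t_iD_i+\frac12\Gamma$. Since $\Gamma\cdot E=1$, observation (a) shows that $A$ is ample. Also $\rho(S)=k+1$.

The lattice points $m_jv_j$ of $E,\Gamma,C$ are $(p_1,0)$, $((p_1+1)/2,1)$, $(0,2)$. Consecutive differences are primitive. All other crossings are at smooth points and have coprime multiplicities. Finally $v_\Gamma(f)=-p_1$ is odd and $\gamma^2=1$ in the orbifold group, so that group is trivial by (c). The orbifold is admissible.

To check (E), push $\Delta+D$ down to $\mathbb F_n$. It takes the form
$$\tfrac12C+(1-u)E+(1-u')F_0+D',\qquad D'\equiv uE+u'F,$$
where $D'\ge0$ contains neither $E$ nor $F_0$, and $u,u'\le1/5$. Intersecting $D'$ with $F$ and $E$ gives $u,u'\ge0$.

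* At $E\cap F_0$, the other components meet $F_0$ with multiplicity at most $(1-u)+u=1$.
* At other points of $F_0$ or $E$, the corresponding number is at most $\frac12+\frac15$.
* Elsewhere the multiplicity of the boundary is at most $\frac12+D'\cdot(E+(n+1)F)=\frac12+u+u'<1$.

So the pair is lc.

*Proof for $k=1$.* Take $S=\mathbb F_g$, a general $C\in|2E+(2g+1)F|$, general fibres $F_0,F_1$, and a prime $p>30g$. Put
$$\Delta=\tfrac12C+(1-\tfrac1p)E+\tfrac23F_0+\tfrac45F_1.$$
Then $A\equiv\frac1pE+\frac1{30}F$ is ample, and the multiplicities are pairwise coprime.

As in (c), the fundamental group of the complement of $\Delta$ is generated by meridians $\gamma$ of $C$ and $\gamma_1$ of $F_1$. Chosen near a point of $C\cap F_1$, they commute. The orbifold relations $\gamma^2=\gamma_1^5=(\gamma^{2g+1}\gamma_1)^3=1$ kill the group.

Write an effective $D\equiv A$ as $uE+D'$, with $E\not\subset D'$. Then $u\le1/p$, $D'\cdot F\le1/p$ and $D'\cdot E\le1/30$. The multiplicities of $D'$ are at most $1/15$. Inversion of adjunction along $E,F_0,F_1$, and the multiplicity bound elsewhere, give (E). ∎

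**Proposition 3.** *$M(2,2,3)$ is Sasaki–Einstein.*

*Proof.* On $\mathbb F_3$ take a general $C\in|2E+6F|$ and a transverse fibre $F_0$. Blow up the two points of $C\cap F_0$, with exceptional curves $e_1,e_2$. Contract the $(-2)$-curve $F_0$ to obtain $S$, and put $\Delta=\frac23C+\frac12E$. Then $\rho(S)=3$.

The pullback of $A$ is $\frac16E+\frac34F_0+\frac23(e_1+e_2)$. It has degree $1/4$ on $E$ and $1/12$ on each $e_i$, so $A$ is ample. At the singular point the lattice points are $(2,0)$ and $(-1,2)$. Moreover $v_{e_i}(f)=-5$ is prime to $3$. So the orbifold is admissible.

On $\mathbb F_3$, a boundary $\Delta+D$ as in (E) becomes
$$\tfrac23C+(\tfrac23-\beta)E+H+\sum c_qF_q.$$
Here $c_q\ge0$, and $H\ge0$ is horizontal, does not contain $E$, and has $H\cdot F=\beta\le1/6$.

From $H\cdot E\ge0$ we get $\sum c_q+3\beta\le1$. The coefficients of $e_1,e_2$ are nonnegative, so $c_0\ge\frac13-\frac\beta2$. Hence every other $c_q$ is at most $2/3$.

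Inversion of adjunction along the fibres shows that the pair is lc, except possibly where a fibre $F_q$ is tangent to $C$. There the boundary is at most
$$\tfrac23(C+\tfrac12F_q)+\beta(F_q+H/\beta)+(\tfrac13-\beta)F_q,$$
where the middle term is omitted if $\beta=0$. This is a convex combination of lc boundaries. So (E) holds. ∎

The next statement belongs to the known theory of conical Kähler–Einstein metrics. We include a proof to cover all cases at once.

**Proposition 4.** *$M(k,1,m)$ is Sasaki–Einstein for $1\le k\le8$ and $m\ge3$.*

*Proof.* Let $S$ be the blow-up of $\mathbb P^2$ at $k$ general points. Take a smooth $C\in|-K_S|$ and $\Delta=bC$, so that $A=C/m$. The group $\pi_1(S\setminus C)$ is generated by a meridian, which an exceptional curve kills. So the orbifold is admissible.

By [LTW] (see also [JKPW, §2]) it suffices to show that its $\delta$-invariant exceeds $1$.

Suppose the centre of $v$ is not contained in $C$. Cheltsov's bound $\alpha(S)\ge1/3$ [Ch] gives $T(v)\le3a(v)/m\le a(v)$. The expected vanishing order of $v$ is at most $\frac23T(v)$, so $v$ contributes at least $3/2$.

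At a point $z\in C$, apply the Abban–Zhuang estimate [AZ] to the flag $z\in C$. The divisor $A-uC=(1/m-u)C$ is nef until it vanishes. The two expected vanishing orders of the flag are therefore $1/(3m)$ and $(9-k)/(3m)$. The corresponding log discrepancies are $1/m$ and $1$. Thus
$$\delta_z\ge\min\{3,\ 3m/(9-k)\}\ge9/8.\qquad∎$$

**Proposition 5.** *Let $(m,g)$ be $(3,1)$, $(4,1)$, $(5,1)$ or $(3,2)$. Then $M(k,g,m)$ has a positive Sasakian structure for every $k\ge2$.*

*Proof.* Put $n=2g+1$. In $\mathbb P(1,2,n)$ let $G$ be the curve of degree one, and let $C$ be a general curve of degree $2n$. Then $C$ has genus $g$ and meets $G$ transversally at one smooth point. Also $G^2=1/(2n)$, and
$$-(K+bC+G)\equiv tG,\qquad t=n+2-2nb>0.$$

Let $p$ be a large multiple of $60$, and put $y=bp+1$. Blow up $k-1$ general points of $G$, with exceptional curves $e_i$. At $C\cap G$ make the weighted blow-up with $v_\Gamma(G)=y$ and $v_\Gamma(C)=1$. Call the composite $\pi:S\to\mathbb P(1,2,n)$, and put $\Delta=bC+(1-1/p)G$. Then $\rho(S)=k+1$ and
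$$A\equiv(t+\tfrac1p)\pi^*G-\tfrac1p\Big(\Gamma+\sum e_i\Big),\qquad A\cdot G=\frac{t+1/p}{2n}-\frac kp.$$
For large $p$ this is ample by (a).

The four differences to be tested for primitivity are
$$(p-y,-1),\quad(y,1-m),\quad(p+1,-2),\quad(p+g+1,-n).$$
All are primitive, because $2$, $m$ and $n$ divide $p$. The integers $v_{e_i}(f)=-2n$ and $v_\Gamma(f)=1-2ny$ are coprime. So the orbifold is admissible. ∎

## 4. The bound in genus one

**Theorem 6.** *Let $(S,\Delta)$ be a del Pezzo orbifold with a branch curve $C$ of genus one and multiplicity $m\ge3$. If $m\ge6$, or if (K) holds, then $\rho(S)\le9$.*

We distinguish two cases, according to whether some divisor $v\ne C$ has $a(v)\le1/3$.

### 4.1. All divisors other than $C$ have $a(v)>1/3$

On the minimal resolution $Y$ of $S$, write $K_Y+bC+B=-A$. The divisor $B\ge0$ has normal crossing support and coefficients $<2/3$.

Since $A\cdot C=C^2/m-B\cdot C>0$, the curve $C$ is nef and big. As $Y$ is rational and $C$ has genus one, $K_Y+C\sim Z$ for some $Z\ge0$ with $Z\cdot C=0$. If $Z\ne0$, then $Z^2<0$, so $Z$ contains a $(-1)$-curve disjoint from $C$. Contracting such curves repeatedly gives $\pi:Y\to Y_0$ with
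$$-K_{Y_0}\sim C,\qquad Z=K_{Y/Y_0},\qquad \rho(Y_0)=10-C^2\le9.$$
We may assume $Z\ne0$.

For $j=2,3$ put $D_j=(j-1)Z+\lfloor jB\rfloor$. Then
$$-D_j\equiv K_Y+\{jB\}+jA+(1-j/m)C.$$
By Kawamata–Viehweg vanishing, $\mathcal O_Y(-D_j)$ has no higher cohomology and no higher direct images under $\pi$. In particular $D_2$ is connected. The subscheme $V\subset Y_0$ with ideal $J=\pi_*\mathcal O_Y(-D_3)$ satisfies
$$H^0(\mathcal O_V)=\mathbb C,\qquad H^1(\mathcal O_V)=0.$$

The divisorial part of $V$ is the reduced curve $R=\pi_*\lfloor3B\rfloor$. At a point $z$ blown up by $\pi$ we have $J\subset\mathfrak m_z^2$, so $V$ is not a single reduced point. The condition on $H^0$ then excludes isolated and embedded points, and $V=R$. Thus $R$ is a tree of smooth rational curves with normal crossings.

Let $\Gamma$ be $\pi$-exceptional, with coefficient $s\ge1$ in $Z$ and $c$ in $B$. Since $J=\mathcal O(-R)$ and $(Y_0,R)$ is lc,
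$$2s+\lfloor3c\rfloor\le v_\Gamma(R)\le s+1.$$
Hence $s=1$, $c<1/3$, and $\Gamma$ is the blow-up of a node of $R$. So $Z$ is a disjoint union of $(-1)$-curves, and none of them is contracted on $S$.

Since $A\cdot\Gamma>0$, the two components of $R$ meeting $\Gamma$ have coefficients in $B$ with sum $<1$. One of them, say $G_\Gamma$, has coefficient in $[1/3,1/2)$. This is not an orbifold coefficient, so $G_\Gamma$ is contracted on $S$.

We claim that $\Gamma\mapsto G_\Gamma$ is injective. We may assume that $Z$ has at least two components. As $D_2=Z+\lfloor2B\rfloor$ is connected, each $\Gamma$ meets $\lfloor2B\rfloor$, and it does so in exactly one point. Hence $\lfloor2B\rfloor$ is connected. Its image is a subtree of $R$ that does not contain $G_\Gamma$ and meets it at $\pi(\Gamma)$. Since $R$ is a tree, $G_\Gamma$ meets this subtree only once. This proves the claim.

So $Y\to S$ contracts at least as many curves as $\pi$ does, and $\rho(S)\le\rho(Y_0)\le9$.

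### 4.2. Some divisor other than $C$ has $a(v)\le1/3$

There are finitely many such divisors. Among those of least log discrepancy choose $G$ with $T(G)$ maximal. Write $a=a(G)\le1/3$ and $T=T(G)>0$.

Let $S'\to S$ extract $G$, or let $S'=S$ if $G$ is a curve on $S$. Write
$$K_{S'}+(1-a)G+\Theta=-A,$$
where $\Theta\ge bC$ is the rest of the orbifold boundary. The surface $S'$ is of Fano type.

**Step 1: a minimal model program.** Increase $x$ from $0$. Whenever $A-xG$ is about to stop being nef, contract an extremal ray on which it vanishes and $G$ is positive. We keep the names $A,G,\Theta$ for their pushforwards.

Every contracted curve is rational and meets $G$. Neither $G$ nor $C$ is contracted. The process ends at $x=T$ with a Mori fibre space $W$.

This is not a fibration over a curve. A general fibre $f$ would have $G\cdot f\ge1$ and $C\cdot f\ge2$, giving
$$0=(K+(1-a+T)G+\Theta)\cdot f>-2+\tfrac23+\tfrac43.$$
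So $\rho(W)=1$ and $A\equiv TG$ on $W$. Put $w=G^2>0$ on $W$. We must show that at most eight curves have been contracted.

**Step 2: singularities along $G$.** The surface $W$ is rational with rational singularities. Hence $h^0(K_W+\Gamma)=h^1(\mathcal O_\Gamma)$ for every irreducible curve $\Gamma$. In particular $K_W+C$ is effective. Since $-(2K_W+C+G)$ is ample, $K_W+G$ is not effective. So $G\cong\mathbb P^1$.

On the minimal resolution of $W$, the smooth curve $G$ and the exceptional curves have normal crossings. We can therefore obtain a log resolution of $(W,C+G)$ by further blowing up only points of the strict transform of $C$. Each exceptional divisor $v$ of this resolution has log discrepancy $\kappa\le1$ for $(W,C)$. Let $\ell$ be its log discrepancy for $(W,G+\frac12C)$.

Let $N\ge0$ be the exceptional divisor on $S'$ by which the pullback of $A$ from $W$ exceeds $A$. The log discrepancy of $v$ for $(W,(1-a)G+\Theta)$ is $a(v)+v(N)$.

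Suppose $\ell\le0$. Since $b\ge(1+a)/2$, we have
$$a\le a(v)\le a(v)+v(N)\le(1-a)\ell+a\kappa\le a.$$
Thus $a(v)=a$, $v(N)=0$, $\ell=0$ and $\kappa=1$. The last two equalities give $v(G)=1+\frac12v(C)$ on $W$.

The pullback of $TG$ from $W$, minus $N$, is effective and numerically equivalent to $A$. So $T(v)\ge T\cdot(1+\frac12v(C))$. By the choice of $G$, we get $v(C)=0$.

Therefore $(W,G+\frac12C)$ is lc, and it is plt along $C$.

**Step 3: there are exactly three special points.** For $z\in G$ put
$$\gamma_z=(C\cdot G)_z,\qquad\theta_z=((\Theta-bC)\cdot G)_z.$$
By Step 2 and §2.2, $\delta_z+\gamma_z\le1$, with equality if $z\in C$. Adjunction gives
$$\sum(\delta_z+\gamma_z)=2+w+(K_W+C)\cdot G\ge2+w,\tag{2}$$
$$\sum(\delta_z+b\gamma_z+\theta_z)=2+(a-T)w.\tag{3}$$

Call $z$ *special* if $\delta_z+\gamma_z>0$. By (2) there are at least three special points. Subtracting (2) from three times (3) gives
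$$\sum\varepsilon_z<4,\qquad\varepsilon_z=2\delta_z+(3b-1)\gamma_z+3\theta_z.$$

Each special point has $\varepsilon_z\ge1$. So there are exactly three, say $z_1,z_2,z_3$. Each has $\varepsilon_z<2$, and $\Theta$ meets $G$ nowhere else.

The inequality $\varepsilon_{z_i}<2$ forces $\delta_{z_i}=1-1/\iota_i<1$. It also allows at most one branch of $\Theta$ through $z_i$, with intersection number $1/\iota_i$. So $(W,G+\Theta)$ is plt along $G$.

Let $2\le r_1\le r_2\le r_3$ be the orders of the $z_i$. Equations (2) and (3) become
$$0<w\le w+(K_W+C)\cdot G=w_0:=1-\sum_{z_i\notin C}\frac1{\iota_i},\qquad\sum\frac1{r_i}=1+(T-a)w.\tag{4}$$

**Step 4: counting contracted curves.** Let $V$ be a surface reached by contractions at times $x\le a$. Suppose that $(V,G+\Theta)$ is plt along $G$, with orders $r_z$. We claim that
$$\rho(S')-\rho(V)\le\sum_z n(r_z)+(\max_z r_z)\,\frac{(A\cdot G)_V}{a}.\tag{5}$$

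These contractions are nonnegative for $K+G+\Theta=-(A-aG)$. So a curve $\Gamma$ contracted to $z$ has log discrepancy at most $1/m_\Gamma\le1$ for $(V,G+\Theta)$.

This pair is toric and plt at $z$, so non-toric divisors over $z$ have log discrepancy $>1$. Hence $\Gamma$ is toric. In coordinates with $v_G=(1,0)$, toric log discrepancies for this pair equal $h/r_z$. Thus $h(m_\Gamma v_\Gamma)\le r_z$.

Apply Lemma 1 to $\varphi=a(\cdot)$, taking for $Q$ the second ray multiplied by its orbifold multiplicity. Since $A\cdot\Gamma>0$ on $S'$, the function is convex and the points $m_\Gamma v_\Gamma$ are corners.

Let $N_z$ be the part over $z$ of the difference between the pullback of $A$ from $V$ and $A$. Its coefficient along $\Gamma$ is $(\lambda-\varphi)(v_\Gamma)$. Only the first of these curves meets $G$, with intersection number $1/h(v_\Gamma)$. So $a\mu(P_1)=N_z\cdot G$. Finally $\sum N_z\cdot G\le(A\cdot G)_V$, because $A$ is nef. This proves (5).

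**Step 5: the case $T\le a$.** Take $V=W$ and put $\mu=Tw/a>0$. We must show that
$$\nu:=n(r_1)+n(r_2)+n(r_3)+\lfloor r_3\mu\rfloor\le8.$$

Put $u_i=3/r_i$ if $z_i\in C$, and $u_i=2/r_i$ otherwise. Then $u_i\le1$. By (4), using $a\le1/3$ and $\sum1/r_i\le1$,
$$0<\mu\le w-3\Big(1-\sum\frac1{r_i}\Big)\le u_1+u_2+u_3-2.\tag{6}$$
In particular $r_3\mu\le3$.

Suppose $r_2\ge4$. Then (6) gives $r_2\le5$ and $0<r_3\mu\le3-r_3/4$. Hence $r_3\le11$ and $n(r_3)+\lfloor r_3\mu\rfloor\le4$. So $\nu\le8$.

If $r_2\le3$ and $r_3\le10$, then $\nu\le1+1+3+3=8$.

It remains to treat $r_2\le3$ and $r:=r_3\ge11$. By (6), $u_1=u_2=1$. So some number $s$ of the points $z_1,z_2$ lie on $C$ and have $\iota=1$, $m=3$. The others have $\iota=2$ and order $2$. Since $0<w_0\le s/2$, we have $s\in\{1,2\}$. Inequality (6) reads
$$0<\mu\le\frac3r-\Big(\frac s2-w\Big).\tag{7}$$

Put $\gamma=C\cdot G$ and $e=(K_W+C)\cdot C$. As $\rho(W)=1$, (4) gives $w=\gamma w_0/(\gamma+e)$. By adjunction, $e$ is the degree of the different on the normalization of $C$. So either $e\ge1/2$, or $e=0$ and $C$ lies in the smooth locus of $W$. Write $\iota=\iota_3$. There are three possibilities.

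* *$z_3\in C$.* Then $r=3\iota$, $w_0=s/2$, $\gamma=s+1/\iota$ and $e\ge1-1/\iota$. So $s/2-w\ge(1-1/\iota)/4$, and (7) gives $r\le12$.
* *$z_3\notin C$ and $e\ge1/2$.* Then $w_0=s/2-1/\iota$ and $\gamma=s$. So $s/2-w\ge\frac16+\frac2{3r}$, and (7) gives $r\le13$.
* *$z_3\notin C$ and $e=0$.* Then $s/2-w=1/\iota$, and $C^2=2s+4s/(s\iota-2)$ is an integer. So $\iota\le6$. By (7), $r<3\iota$, whence $r\le2\iota\le12$.

In each case $n(r)\le4$ and $r\mu<3$. So $\nu\le1+1+4+2=8$.

**Step 6: the case $T>a$.** A special point of order $2$ is not on $C$ and has $\iota=2$. Since $w_0>0$, there is at most one such point. As $\sum1/r_i>1$, the orders are $(2,3,r)$ with $r\in\{3,4,5\}$.

The curve $C$ passes through some $z_i$, and then $r_i=m\iota_i\le5$. So $m\le5$, and we may use (K): $T\le3a$.

Every special point on $C$ has order $m$. Hence (4) gives $w\le\frac12,\frac14,\frac3{10}$ for $r=3,4,5$ respectively. Also $(T-a)w=\frac16,\frac1{12},\frac1{30}$. Therefore
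$$\frac1{T-a}\le3\quad(r=3,4),\qquad\frac1{T-a}\le9\quad(r=5).\tag{8}$$

Let $V$ be the surface reached after all contractions at times $x\le a$. Let $\psi(x)=(A-xG)\cdot G$, computed on the surface at time $x$. Each contraction increases $G^2$, so $\psi$ is concave. It is nonnegative, vanishes at $T$, and is positive just below $T$. Hence $\eta:=\psi(a)>0$ and $(G^2)_V\le\eta/(T-a)$. It follows that
$$\frac{(A\cdot G)_V}{a}\le\frac{\eta T}{a(T-a)}\le\frac{3\eta}{T-a}.\tag{9}$$

On $V$, the different $\mathrm{Diff}_G(\Theta)$ has degree $2-\eta<2$. Each later contraction is negative for $K+G+\Theta$. It strictly lowers the different at one point and leaves it unchanged elsewhere.

So on $V$ and all later surfaces, the different has degree $<2$ and has coefficients at least $\frac12,\frac23,\frac23$ at the three points. All its coefficients are then $<1$, and these pairs are plt along $G$. Up to ordering, the orders on $V$ are $(2,3,r')$ with $r\le r'\le5$, and at most $r'-r$ contractions follow.

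We have $r'\eta=\frac12,\frac13,\frac16$ for $r'=3,4,5$. By (5) and (9), the total number of contractions is at most
$$2+n(r')+\Big\lfloor\frac{3r'\eta}{T-a}\Big\rfloor+(r'-r).$$
By (8), this is bounded as follows.

| Case | Bound |
|---|---|
| $r'=3$ | $2+1+4+0=7$ |
| $r'=4$ | $2+2+3+1=8$ |
| $r'=5$, $r\le4$ | $2+2+1+2=7$ |
| $r'=r=5$ | $2+2+4+0=8$ |

Thus $\rho(S)\le\rho(S')\le9$, and Theorem 6 is proved. ∎

## 5. Multiplicity three and higher genus

**Theorem 7.** *Let $(S,\Delta)$ be a del Pezzo orbifold with $\rho(S)\ge2$ and a branch curve $C$ of multiplicity $3$ and genus $g\ge2$. If $g\ge3$, or if (K) holds, then $\rho(S)\le5-g$.*

### 5.1. A normal form

The minimal resolution $Y$ of $S$ has a $\mathbb P^1$-fibration, with fibre $F$. From $(K_Y+\frac23C)\cdot F<0$ we get $C\cdot F=2$.

Represent $A$ by a small multiple of a general very ample curve. In this section $a(v)$ denotes the log discrepancy for $(S,\Delta+A)$. This changes neither the set of vertical divisors with $a(v)\le1$ nor their log discrepancies. On any birational model, write the crepant boundary as $\frac23C+D$, so that $K+\frac23C+D\equiv0$.

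Contract $Y$ over $\mathbb P^1$ to some $\mathbb F_n$. If the image of $C$ has arithmetic genus $g'\ge2$, then
$$D\equiv\tfrac23E+\tfrac13(n+4-2g')F.$$
This divisor is effective and big, so $n>0$. Write the coefficient of $E$ in $D$ as $\frac23-\beta$. Intersecting the rest of $D$ with $F$ and with $E$ gives
$$0<\beta\le\tfrac13.$$

Choose a fibre coordinate with $E=\{y=\infty\}$ and complete the square in the equation of $C$. This gives a birational model $\mathbb F_{g+1}$ on which $C$ is smooth and disjoint from the negative section $E$. There
$$D=(\tfrac23-\beta)E+H+\sum c_qF_q,$$
where $H\ge0$ is horizontal, does not contain $E$, and has $H\cdot F=\beta$. Intersecting with $E$ gives
$$\sum c_q+H\cdot E+(g+1)\beta=\frac{5-g}3.\tag{10}$$

Let $k_q$ be the number of components of the fibre of $Y$ over $q$ that are curves on $S$. Since $A\cdot F>0$, we have $k_q\ge1$.

The horizontal part of the boundary on $\mathbb F_{g+1}$ has multiplicity $\le1$ everywhere. If $c_q<0$, every divisor over $q$ would thus have log discrepancy $>1$, contradicting $k_q\ge1$. Hence $c_q\ge0$.

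If $F_q=\{x=0\}$ is tangent to $C=\{y^2=x\}$, let $G_q$ be the monomial valuation with weights $(2,1)$ on $(x,y)$. Since $v_{G_q}(H)\le\beta$,
$$c_q\ge\tfrac56-\tfrac12a(G_q)-\tfrac12\beta.\tag{11}$$

**Lemma 8.**

1. *If $k_q\ge2$, then $c_q\ge\frac13-\frac\beta2$.*
2. *If $k_q\ge3$, then $c_q\ge\frac23-\frac\beta2$.*
3. *If $k_q\ge4$, then $F_q$ is tangent to $C$ and $a(G_q)<\frac16$.*

### 5.2. Proof of Lemma 8

Write $c=c_q$ and $k=k_q$. From (10) we use only
$$c+H\cdot E+3\beta\le1.\tag{12}$$

In the transverse case put $G=F_q$ and $d=1$. In the tangent case put $G=G_q$ and $d=2$, and pass to the surface obtained by extracting $G$ and contracting $F_q$. In both cases the fibre is $dG=\{x=0\}$.

Put $a=a(G)$ and $p=1/a$. In the tangent case we may assume $p\le6$, since otherwise (11) gives all three assertions.

**The three arms.** There are three marked points on $G$, each with a local toric structure. We call their cones *arms*, and use coordinates $(i,h)$ with $v_G=(1,0)$.

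* In the transverse case there are two *$C$-arms*, each with $Q=3v_C=(0,3)$. There is also an *$E$-arm*, with $v_E=(0,1)$.
* In the tangent case there is one $C$-arm, with $Q=(0,3)$. There is an $E$-arm at an $A_1$-point, with $v_{F_q}=(0,1)$ and $v_E=(-1,2)$. The other $A_1$-point gives the *short arm*, with $Q=(-1,2)$. We choose its second axis not contained in $H$.

Let $M_1,M_2,M_3$ be the local intersection numbers of $H$ with $G$ at these points, with $M_3$ belonging to the $E$-arm. Then $\sum M_j\le\beta/d$. The inequality is strict if $G$ is a curve on $S$, because $A$ then meets $G$ at general points.

For a monomial valuation $P$ in the $j$-th arm,
$$a(P)=\frac ad P(x)+\sigma h(P)-P(H),\qquad0\le P(H)\le M_jh(P).\tag{13}$$
Here $\sigma=\frac13$ on a $C$-arm, $\sigma=\frac12$ on the short arm, and $\sigma=(\frac13+\beta)/d$ on the $E$-arm. The function $a(\cdot)$ is convex on each arm.

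**Every curve of $S$ over $q$ is $G$ or is toric in an arm.** Suppose not. On some smooth model obtained by toric blow-ups, the centre of such a curve is a point lying on a vertical toric divisor $\Gamma_0$ and on no other toric divisor. At that point $H$ has multiplicity at least $\min\{1,a(\Gamma_0)\}$. Hence
$$\beta\ge v_{\Gamma_0}(x)\min\{1,a(\Gamma_0)\}.$$

In the transverse case (13) gives $a(\Gamma_0)\ge a$, while (12) gives $\beta\le a/3$. This is a contradiction.

In the tangent case (11) and (12) give $\beta\le(1+3a)/15$. If $\Gamma_0\ne G$, then (13) gives $a(\Gamma_0)\ge a/2+1/6>\beta$. If $\Gamma_0=G$, then $2a>\beta$ because $a\ge1/6$. Both are contradictions.

Since $A$ meets each curve $\Gamma$ of $S$ at general points, $P\mapsto P(H)$ is not linear near $v_\Gamma$. So each such curve $\Gamma\ne G$ over $q$ gives a corner $m_\Gamma v_\Gamma$. From now on we count only these corners.

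**The total weight.** Enlarge the $E$-arm to the ray through $Q=3v_E-v_{F_q}$. This point is $(-1,3)$ in the transverse case and $(-3,5)$ in the tangent case. Extend $a(\cdot)$ linearly between $v_E$ and $Q$, with value $1$ at $Q$.

The extension is convex. Indeed, the linear piece of $a(\cdot)$ adjacent to $v_E$ has value $c+(H\cdot E)_q+3\beta$ at $Q$, where the local intersection number is taken on $\mathbb F_{g+1}$. This is at most $1$ by (12).

By (13), a corner in one of the first two arms has $a\mu\le M_j$. A corner in the $E$-arm has
$$a\mu\le M_3+\frac{1+a/d}{h(Q)}-\frac{1/3+\beta}{d}.$$
By convexity, the right side is nonnegative even if that arm has no corner. Adding these bounds, for any choice of at most one corner in each arm we get
$$\sum\mu\le\bar\mu,\qquad\bar\mu=\begin{cases}1/3&\text{(transverse)},\\(p+3)/30&\text{(tangent)}.\end{cases}\tag{14}$$
If $G$ is a curve on $S$, then $p$ is an integer and (14) is strict. The rest of the proof is arithmetic with (1) and (14).

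**The transverse case.** Here $a=1-c$, so $p\ge1$. Every corner has $i\ge1$. Its weight is $(i-p)/h+p/3$ on a $C$-arm and $(i-p)/h+(p+1)/3$ on the $E$-arm.

If $p=1$, every corner has weight at least $1/3$. Weights strictly decrease along an arm, so (14) gives $k=1$.

Let $p>1$. Then $\mu\le1/3$ forces $h\le3$. By Lemma 1 each arm has at most one corner. If $G$ is on $S$, all weights lie in $\frac16\mathbb Z$, so there is at most one corner in all. Thus $k\le3$, with equality only if all three arms have corners.

For $p<3$, the only possible corner in the $E$-arm is $(1,1)$, and it requires $3/2\le p<2$. In that range every corner in a $C$-arm has weight $>1/6$. So $k=3$ implies $p\ge3$, that is, $c\ge2/3$.

Finally, suppose $k\ge2$ and $c<1/3$. Then $1<p<3/2$, so both $C$-arms have corners. By (13), $1\ge a+\frac13-M_j$ for $j=1,2$. Adding gives $c\ge\frac13-\frac\beta2$.

**The tangent case.** By (11), it suffices to prove that $k=1$ for $p<1$, that $k\le2$ for $p<3$, and that $k\le3$ for $p\le6$.

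Let $p<1$. A corner satisfies $1\ge\frac a2P(x)+\frac h6$, so $P(x)=1$ and $h=1$. There are two candidates. The one in the $E$-arm has weight $(3-4p)/5$, and the one in the short arm has weight $(1-p)/2$. If the first weight is positive, the second exceeds $\bar\mu$. So $k=1$.

Now let $1\le p\le6$, so that $\bar\mu\le3/10$. The arms behave as follows.

* *Short arm.* By (13), $h\le2$, and $h=2$ would give $\mu\ge1/2$. So $h=1$ and $\mu=i+(1-p)/2$. There is at most one corner. There is none if $p$ is an integer or $p<2$. If there is one and $p>4$, then $9/2\le p<5$.
* *$C$-arm.* Here $\mu=(i-p)/h+p/3<1/3$ forces $h\le2$. By Lemma 1 there is at most one corner. There is none for $p=1$ or $p=6$. For $9/2\le p\le5$, its weight is at least $1/6$.
* *$E$-arm.* Put $j=i+h$. Corners have $j>h/2$, and $j(Q)=2$. The weight is $\mu=(j-p)/h+(p-2)/5$. The condition $0<\mu\le\bar\mu$ reads
$$p-\frac{(p-2)h}5<j\le p-\frac{(p-3)h}6.\tag{15}$$
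Together with $j>h/2$, this gives $h\le5$.

Suppose $1\le p<3$. Then (15) forces $j=2$ and $p<2$. The line $j=2$ contains $Q$, so the $E$-arm has at most one corner, and has none for $p\ge2$. With the first two items, this gives $k\le2$ in each of the cases $p=1$, $1<p<2$, $p=2$ and $2<p<3$.

Suppose $3\le p\le6$. Then (15) gives $3\le j\le5$ and $j\le p=j(P_0)$. By convexity, $j$ strictly decreases along the corners of the $E$-arm.

If there were three corners, the values of $j$ at $P_1,P_2,P_3,Q$ would be $5,4,3,2$. The three increments of $h$ would be nonnegative and strictly decreasing, with sum at most $4$. So the last two would be $1,0$, and $P_2$ would have $j=h=4$. Then $\mu(P_2)=(12-p)/20\ge\bar\mu$. This contradicts $\mu(P_2)<\mu(P_1)\le\bar\mu$.

So the $E$-arm has at most two corners, and two require $p>4$. If $k\ge4$, we therefore need two corners in the $E$-arm, one in the $C$-arm, and either $G$ on $S$ or a corner in the short arm. This forces $9/2\le p\le5$.

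The second corner of the $E$-arm then has $j=3$. Positivity of its weight gives $h\ge4$, so its weight is at least $(7-p)/20\ge1/10$. The first corner has larger weight. The total weight thus exceeds $\frac1{10}+\frac16=\frac4{15}\ge\bar\mu$, contradicting (14). ∎

### 5.3. Proof of Theorem 7

**No fibre has $k_q\ge4$.** Suppose one does. Then $a=a(G_q)<1/6$, and (11) gives $c_q>\frac34-\frac\beta2$. By (10), we have $g=2$ and $\beta<1/10$, and every other fibre has $c_{q'}<\frac13-\beta$. We show that (K) fails.

Let $\hat Y\to S$ be the terminalization of $(S,\Delta)$. This is the smooth surface extracting exactly the exceptional divisors of log discrepancy $\le1$. Its crepant boundary $\hat\Delta$ is effective, and $\hat Y$ is of Fano type.

All curves of $\mathbb F_3$ appear on $\hat Y$, so $\hat Y\to\mathbb F_3$ is a morphism. It is an isomorphism away from $F_q$, because $\frac23C+D$ has multiplicity $<1$ there.

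On $\hat Y$ we have $(K+\frac23C)\cdot C<0$, so $C^2>6$. On $\mathbb F_3$ we have $C^2=12$. So at most five of the blown-up points lie on $C$.

Let $\Gamma\ne E,C$ be a horizontal curve, with $\Gamma\cdot F=s$. On $\mathbb F_3$ we have $\Gamma\cdot C\ge6s$. The multiplicities of $\Gamma$ at the successive blown-up points of $C$ are nonincreasing. The first two have sum at most $s$, as both points lie on $F_q$. Hence $\Gamma\cdot C\ge6s-\frac52s>1$ on $\hat Y$.

It follows that $\Gamma$ is not exceptional over $S$, since exceptional curves are toric and meet $C$ at most once. Its coefficient in $\hat\Delta$ is at most $\beta<1/2$, so it is zero. Then $-K\cdot\Gamma\ge\frac23C\cdot\Gamma>1$, and adjunction gives $\Gamma^2\ge0$. The other fibres are curves on $S$ with coefficient $<1/2$, so their coefficients also vanish.

Consequently, all negative curves of $\hat Y$, and all components of $\hat\Delta-\frac23C$, lie among $E$ and the components of the fibre over $q$. These curves form a basis of $\mathrm{Pic}\,\hat Y$. Since $\hat Y$ is of Fano type and $\rho(\hat Y)\ge3$, its effective cone is generated by negative curves. So $A$ has nonnegative coefficients in this basis.

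Let $\Delta^+$ be the crepant pullback to $\hat Y$ of the boundary $\frac23C+\frac23E+F_q$ on $\mathbb F_3$. Then $K+\Delta^+\equiv0$, so the expression of $A$ in the basis is $\Delta^+-\hat\Delta$. The coefficient of $G_q$ in $\Delta^+$ is $4/3$. Therefore
$$T(G_q)\ge\tfrac43-(1-a)=a+\tfrac13>3a,$$
contradicting (K).

**The count.** Put $\kappa=\sum(k_q-1)$, and let $t$ be the number of fibres with $k_q\ge2$. Let $\epsilon=1$ if $E$ is a curve on $S$, and $\epsilon=0$ otherwise. Then
$$\rho(S)\le1+\epsilon+\kappa.$$

Since all $k_q\le3$, Lemma 8 and (10) give
$$\frac\kappa3+\Big(g+1-\frac t2\Big)\beta+H\cdot E\le\frac{5-g}3.\tag{16}$$
Each of the $t$ fibres has $c_q\ge1/6$, so (10) gives $t\le5$. Hence (16) gives $\kappa\le4-g$. This proves the theorem when $\epsilon=0$.

If $\epsilon=1$, then $\frac23-\beta\in[\frac13,\frac23)$ is an orbifold coefficient, so $\beta=1/6$. Also $H\cdot E>0$, since $A$ meets $E$ at general points. Using $t\le\kappa$ in (16), we get $\kappa<6-2g$. So $g=2$, $\kappa\le1$ and $\rho(S)\le3$. ∎

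## 6. Proofs of Theorems A and B

*Necessity.* Let $L$ be closed, simply connected, spin and positive Sasakian. If $H_2(L)$ is torsion free, Smale's theorem shows that $L$ is $S^5$ or a connected sum of copies of $S^2\times S^3$.

Otherwise $L=M(k,g,m)$ with $k=\rho(S)-1$, by (F1). Result (P2) gives the possible pairs $(m,g)$, the condition involving $30$, and the last two rows of the table. Theorem 6 gives $k\le8$ for $m\ge6$. Theorem 7 gives $k\le4-g$ for $m=3$ and $g=3,4$.

If $L$ is Sasaki–Einstein, then (K) holds by (F2). The same two theorems then give $k\le8$ for $g=1$ and $m=3,4,5$, and $k\le2$ for $(m,g)=(3,2)$.

*Sufficiency.* The torsion-free manifolds are covered by (P1) and the round sphere. The entries with $k=0$ are covered by (P3). The manifolds $M(1,2,4)$, $M(1,2,3)$ and $M(1,3,3)$ are covered by (P2) and (P4). Propositions 2, 3 and 4 give all the other entries of the third column. Proposition 5 gives the additional entries of the fourth. ∎
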